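\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Prob}[Th]{Problem}
\newtheorem*{Rem}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbf E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\gs}{\mathfrak g}

\begin{document}

\title[Positive exponential sums with equal coefficients]{Positive exponential sums with equal coefficients and Chowla's cosine problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every large $n$ we construct a set of $n$ positive integers whose cosine sum is everywhere at least $-\sqrt n\exp(-c(\log n)^{1/18})$. Thus Chowla's conjecture, which predicts a value below $-c\sqrt n$, fails by a factor larger than any power of $\log n$.
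\end{abstract}

\maketitle

\section{Introduction}

Our subject is the smallest constant term that makes an exponential sum positive when all its other coefficients are $0$ or $1$. Matolcsi and Ruzsa \cite{MR} investigated positive exponential sums with prescribed frequencies and arbitrary coefficients. For a random set they took equal coefficients, and they expected that with this choice negative values of square root size cannot be avoided. For an arbitrary set of integers the corresponding question is an old one.

\begin{Def}
For a finite set $A$ of positive integers write
\[ K(A)=-\min_{x\in\R}\sum_{a\in A}\cos ax, \]
and let $K(n)$ be the infimum of $K(A)$ over all sets with $n$ elements.
\end{Def}

The positive differences of a Sidon set show that $K(n)\ll\sqrt n$, and Chowla \cite{Chowla} conjectured that this is the true order of magnitude. Ruzsa \cite{Ruzsa}, refining a method of Bourgain \cite{Bourgain}, proved $K(n)\ge\exp(c\sqrt{\log n})$. Polynomial lower bounds were found by Bedert \cite{Bedert} and by Jin, Milojevi\'c, Tomon and Zhang \cite{JMTZ}. Bedert reached the exponent $1/5$, and Shankar \cite{Shankar} has recently raised it to $1/4$. In the upper estimate only the constant has been improved, the best result being $K(n)\le(1/2+o(1))\sqrt n$ by Bu et al.\ \cite{Bu}.

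We show that the conjecture is false.

\begin{Th}\label{main}
There are absolute constants $c,C>0$ with the following property. For every sufficiently large $n$ there is a set $A$ of $n$ positive integers such that
\[ \sum_{a\in A}\cos ax\ge-\sqrt n\,\exp\bigl(-c(\log n)^{1/18}\bigr)\qquad\text{for all }x\in\R, \]
and $\max A\le n\exp\bigl(C(\log n)^{1/3}\bigr)$.
\end{Th}

Reducing $A\cup-A$ modulo a number $m>2\max A$, we obtain the following.

\begin{Cor}
If $n$ is large and $m>2n\exp(C(\log n)^{1/3})$, then there is a circulant graph of order $m$ and degree $2n$ whose eigenvalues are all at least $-2\sqrt n\exp(-c(\log n)^{1/18})$.
\end{Cor}

In groups with many subgroups, and for general graphs, quadratic forms are known to beat the square root; see Calderbank and Kantor \cite{CK} and de Caen \cite{deCaen}. To move such an example to the integers one has to cut it off. A sharp cutoff destroys positivity. A smooth cutoff produces fractional coefficients, and rounding them at random brings the square root back. So we need a smooth cutoff whose values are almost all near $0$ or $1$.

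In Sections \ref{sectwist} and \ref{secround} we construct such a function for a twisted notion of positivity. We round a smooth bump in small steps, and compensate each rounding error by a narrower bump at the origin. The twist allows us to put the new bump on a set disjoint from everything built before. In Section \ref{secmatrix} we show that singular symmetric $3\times3$ matrices realize the twist through the ordinary Fourier transform. In Section \ref{secrandom} we superpose many random copies to remove the errors of this realization, and in Section \ref{secint} we prove Theorem \ref{main}.

Some ingredients have close relatives elsewhere. Lemma \ref{matrix} is an elementary variant of the functional equations for prehomogeneous vector spaces over finite fields \cite{DG}. The way small phases add up to a conditional shift in Lemma \ref{bank} resembles the construction of controlled quantum gates \cite{Barenco}. The subspaces in Section \ref{secrandom} come from Delsarte's codes of bilinear forms \cite{Delsarte}.

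We have not optimized the exponent $1/18$. The method does not give a power saving, and we leave this open.

\begin{Prob}
Is there a $c>0$ such that $K(n)\ll n^{1/2-c}$?
\end{Prob}

We write $e(x)=e^{2\pi ix}$ and $\omega=e(1/3)$. The Fourier transform is $\hat f(\gamma)=\sum_x\gamma(x)f(x)$, with an integral in place of the sum for a real variable. All implied constants are absolute, and $J$ is a large parameter.

\section{Twisted positivity}\label{sectwist}

Let $M=3^r$ be large and put $\zeta=e(1/(3M))$. For $a\in\Z_3$ let $[a]$ be its representative in $\{-1,0,1\}$. We define a linear operator $T$ on functions on $\Z_3^N$ by its action on characters:
\[ T\,\omega^{a\cdot s}=\zeta^{[a_1]+\dots+[a_N]}\,\omega^{a\cdot s}. \]
It takes real functions to real functions and preserves the mean and the $L^2$ norm. On a product of functions of separate variables it acts factor by factor.

\begin{Def}
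Let $B$ be one of the groups $\Z_q$, $\R\times\Z_q$, $\Z^d\times\Z_q^d$. For a compactly supported function $f(b,s)$ on $B\times\Z_3^N$ let $\tilde f(\vartheta,s)$ be obtained by applying $T$ in the variable $s$ and the Fourier transform in the variable $b$. We call $f$ \emph{admissible} if $\tilde f\ge0$.
\end{Def}

Sums of admissible functions are admissible, and so are products of admissible functions of separate variables.

\begin{Def}
Let $f(t,y)$ be a function with values in $[0,1]$, where $t\in\Z^d$ and $y$ runs over a finite set. With $e_1,\dots,e_d$ denoting the unit vectors, its \emph{defect} is
\[ \cD(f)=\sum_{t,y}f(t,y)\bigl(1-f(t,y)\bigr)+\sum_{j=1}^d\sum_{t,y}|f(t+e_j,y)-f(t,y)|. \]
\end{Def}

\begin{Prop}\label{model}
For every large $J$ there are $M$, $N=O(J^6)$, and $q,L\le\exp(O(J^3))$ with the following property. Put $B=\Z^6\times\Z_q^6$. There is an admissible function $f:B\times\Z_3^N\to[0,1]$ which satisfies $f(-b,s)=f(b,s)$, vanishes at $b=(t,c)$ unless $\|t\|_\infty\le L$, and has
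\[ \sum f\ge1,\qquad \cD(f)\le e^{-J}\sum f. \]
\end{Prop}

This will be proved in the next section. The only property of $T$ needed there is the following lemma. We call the group $\Z_3^{mM}$ a \emph{bank} of size $m$, and we put
\[ \alpha=\tfrac12\bigl(1+1/M\bigr). \]

\begin{Lemma}\label{bank}
A bank of size $m$ contains pairwise disjoint sets $P_I$, $I\subset\{1,\dots,m\}$, of equal size, such that $T1_{P_I}\ge0$. Moreover, for every $I\ne\emptyset$ there is a partition $P_\emptyset=S_I^+\cup S_I^-$ with $|S_I^+|=\alpha|P_\emptyset|$ such that the function
\[ \varphi_I=1_{S_I^+}-1_{S_I^-}-M^{-1}1_{P_\emptyset}, \]
which has mean $0$, satisfies
\begin{equation}\label{dominate}
|T\varphi_I|\le2\alpha\,T1_{P_I}.
\end{equation}
We also have
\begin{equation}\label{half}
|T1_{S_I^\pm}|\le\alpha\,T1_{P_\emptyset\cup P_I}.
\end{equation}
\end{Lemma}

\begin{proof}
First consider $M$ coordinates $s_u$, indexed by $u\in\Z_3^r$, and put
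\[ \tau=\sum_us_u\in\Z_3,\qquad \nu=\sum_us_uu\in\Z_3^r. \]
The pair $(\tau,\nu)$ is uniformly distributed. The operator $T$ multiplies the character $\omega^{a\tau+b\cdot\nu}$ by $\zeta$ raised to the power $\sum_u[a+b\cdot u]$. This factor is $\omega^a$ if $b=0$, and it is $1$ otherwise. Hence
\begin{equation}\label{switch}
T1_{\tau=j}=1_{\tau=j-1},\qquad T\bigl(\omega^{b\cdot\nu}1_{\tau=0}\bigr)=\omega^{b\cdot\nu}\,T1_{\tau=1}\quad(b\ne0).
\end{equation}

A bank carries $m$ independent pairs $(\tau_i,\nu_i)$. Let $P_I$ be the set where $\tau_i=1$ for $i\in I$ and $\tau_i=0$ for $i\notin I$. By \eqref{switch} we have $T1_{P_I}\ge0$. Fix a function $\epsilon:\Z_3^r\to\{\pm1\}$ with mean $1/M$, put $\nu_I=\sum_{i\in I}\nu_i$, and let $S_I^\pm$ be the part of $P_\emptyset$ where $\epsilon(\nu_I)=\pm1$. The function $\epsilon-1/M$ is a combination of nonprincipal characters, so \eqref{switch} gives
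\[ T\varphi_I=\bigl(\epsilon(\nu_I)-1/M\bigr)\,T1_{P_I}. \]
This proves \eqref{dominate}. Inequality \eqref{half} follows from $1_{S_I^\pm}=\frac12(1\pm1/M)1_{P_\emptyset}\pm\frac12\varphi_I$.
\end{proof}

\section{Rounding a smooth function}\label{secround}

Here we prove Proposition \ref{model}. Most of the work is done with a single real variable.

Let $g_0$ be the fourfold convolution of the indicator of $[-1/2,1/2]$, and put $g(x)=\frac32g_0(4x)$. Then $g$ is even, Lipschitz and supported on $[-1/2,1/2]$, with $0\le g\le g(0)=1$ and $\hat g\ge0$. From $\int g_0=1$ and $\int g_0^2=151/315$ we get
\begin{equation}\label{spline}
\int g^2=\frac{151}{560},\qquad\int g(1-g)=\frac{59}{560}.
\end{equation}
The construction works because $2\cdot59<151$.

Put $R=\lceil e^{10J}\rceil$ and $S=\lceil C_1J\rceil$, where $C_1$ is a large constant. Let $M$ be the least power of $3$ above $C_2J^2$, where $C_2$ is large in terms of $C_1$. For $1\le j\le S$ put $w_j=R^{-j}$ and choose a prime $\ell_j\in[R^{3j},2R^{3j}]$. Let $w_0=\ell_0=1$.

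\subsection*{Pieces}
At each stage we shall have a group $\Omega=\Z_q\times\Z_3^N$, which is a product of some of the groups $\Z_{\ell_j}$ and of some banks. We use the product measure $|\cdot|$ on $\Omega$, where each $\Z_{\ell_j}$ has total measure $1$ and each bank has the uniform measure with $|P_\emptyset|=1$. For $y=(c,s)\in\Omega$ write $\bar y=(-c,s)$.

We shall also have an admissible function $f:\R\times\Omega\to[0,1]$ with $f(-x,\bar y)=f(x,y)$. For $x\ge0$ it is described by a list of \emph{pieces} $(Z,E,E^*,d)$. Here $Z$ is an interval of the form $[iw_j,(i+1)w_j]$ with $i\ge0$, and $E,E^*\subset\Omega$. The set $E^*$ is invariant under $y\mapsto\bar y$, the number $d$ is a nonnegative integer, and
\begin{equation}\label{piece}
|\tilde1_E|\le\alpha^d\,\tilde1_{E^*},\qquad\alpha^{2d}|E^*|\le(1+4/M)^d|E|.
\end{equation}
The sets $Z\times E$ are disjoint apart from endpoints. On each of them $f$ is a function $h(x)$ of $x$ alone, and outside them $f$ vanishes. We start with the trivial group, the function $f=g$, and the single piece $([0,1],\Omega,\Omega,0)$.

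The following operations preserve all these properties.

(a) We may \emph{adjoin a bank} to $\Omega$, multiplying $f$ by $1_{P_\emptyset}$ and the sets $E,E^*$ by $P_\emptyset$. In doing so we may \emph{halve} any piece along some $I\ne\emptyset$, that is, replace it by the two pieces
\[ \bigl(Z,\ E\times S_I^\pm,\ E^*\times(P_\emptyset\cup P_I),\ d+1\bigr). \]
They satisfy \eqref{piece}, by \eqref{half} and the inequality $2\alpha^2/(1-\alpha)\le1+4/M$.

(b) We may \emph{adjoin} $\Z_\ell$, letting $f$ be independent of the new variable and multiplying $E,E^*$ by $\Z_\ell$. In doing so we may \emph{split} any piece into the $\ell$ pieces $(Z,E\times\{c\},E^*\times\{0\},d)$, $c\in\Z_\ell$.

\subsection*{The steps}
We perform $S$ steps. After step $j$ the function $f$ will have Lipschitz constant $O(1/w_j)$ in $x$, and every piece will satisfy
\begin{equation}\label{depth}
\alpha^d\ge\tfrac12\ell_j^{-1/2}.
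\end{equation}
Since $\alpha\le2/3$, this gives $d=O(J^2)$, and by the choice of $M$ we always have $(1+4/M)^d\le1.05$.

We describe step $j$, writing $w=w_j$ and $\ell=\ell_j$. First cut every interval $Z$ into $R$ equal parts. On each new piece $h$ varies by $O(1/R)$. Put
\[ u=\min_Z\min(h,1-h), \]
and call the piece \emph{active} if $u\ge R^{-1/2}$. On an active piece $\min(h,1-h)\le2u$. The \emph{amplitude} of an active piece is the number $a$ defined by
\begin{equation}\label{amp}
4a\,\alpha^{d+1}(\sqrt\ell+1)=1.
\end{equation}
By \eqref{depth} for the previous step, $a=O(R^{-3/2})<u/4$. A halving multiplies $a$ by $1/\alpha\le2$. So we can adjoin $O(J^2)$ banks of size $1$ and halve the active pieces until each of them has
\[ u/4\le a\le u/2. \]

Now assign to each active piece its own nonempty subset $I$ of $\{1,\dots,m\}$, with $m$ as small as possible. Adjoin a bank of size $m$ and the group $\Z_\ell$. Write the new points as $(y,s,c)$, with $y$ in the old group, $s$ in the bank and $c\in\Z_\ell$. Let $\beta$ be the Legendre symbol modulo $\ell$, modified so that $\beta(0)=1$. Then $|\hat\beta|\le\sqrt\ell+1$. For an active piece, with $x_0$ the midpoint of $Z$, define
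\begin{align*}
f_1(x,y,s,c)&=a\,g\bigl((x-x_0)/w\bigr)\,1_E(y)\,\varphi_I(s)\,\beta(c),\\
f_2(x,y,s,c)&=g(x/w)\,1_{E^*}(y)\,1_{P_I}(s)\,1_{c=0}.
\end{align*}
For each active piece we add to $f$ the function
\begin{equation}\label{move}
f_1(x,y,s,c)+f_1(-x,\bar y,s,-c)+f_2(x,y,s,c).
\end{equation}
By \eqref{piece}, \eqref{dominate} and \eqref{amp},
\[ 2|\tilde f_1|\le2a\cdot\alpha^d\cdot2\alpha\cdot(\sqrt\ell+1)\,\tilde f_2=\tilde f_2. \]
The transform of \eqref{move} is $2\operatorname{Re}\tilde f_1+\tilde f_2$, so this function is admissible.

The values of $f$ stay in $[0,1]$. Indeed, $f_1$ is supported on its own piece, and $|f_1|\le0.6u$. The functions $f_2$ are supported over distinct sets $P_I$, while everything else is supported over $P_\emptyset$. The Lipschitz constant is now $O(1/w)$.

Finally we update the list. Each active piece is halved along its own $I$ and split along $\Z_\ell$, so that $f$ again depends only on $x$ on each part. These parts satisfy \eqref{depth}, by \eqref{amp} and $a\le1/4$. For each $f_2$ we add the new piece $([0,w],E',E',0)$, where $E'=E^*\times P_I\times\{0\}$.

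\subsection*{The potential}
Put $\Psi(v)=v(1-v)+\frac1{100}\sqrt{v(1-v)}$, and let $\Phi_j$ be the integral of $\Psi(f)$ over $[0,\infty)\times\Omega$ after step $j$. Operations (a) and (b) do not change this integral. We examine the effect of \eqref{move}.

By \eqref{amp} and \eqref{piece},
\begin{equation}\label{birth}
|E'|=|E^*|/\ell=(4+o(1))\,a^2\alpha^{2d}|E^*|\le4.3\,a^2|E|.
\end{equation}
By \eqref{spline} we have $\int\Psi(g)\le0.111$. Only half of the bump $f_2$ lies in $x\ge0$, so it increases the potential by at most
\[ \tfrac12w\cdot0.111\cdot4.3\,a^2|E|\le0.24\,a^2w|E|. \]
For fixed $x$ and $y$ the function $f_1$ has mean $0$. Hence it decreases the integral of $f(1-f)$ by exactly
\[ \int f_1^2=(1-M^{-2})\tfrac{151}{560}\,a^2w|E|\ge0.26\,a^2w|E|, \]
which pays for $f_2$. Furthermore, the second derivative of $\sqrt{v(1-v)}$ is $-\frac14(v(1-v))^{-3/2}$, and this is at most $-\frac14(3u)^{-3/2}$ for all values $v$ that occur on the piece. So the integral of $\sqrt{f(1-f)}$ decreases by $\gg u^{-3/2}a^2w|E|\gg\sqrt u\,w|E|$. The piece contributed $O(\sqrt u\,w|E|)$ to the potential. Thus the net decrease is at least a fixed positive proportion $c_0$ of this contribution.

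In particular $\Phi_j\le\Phi_{j-1}$. By \eqref{birth} and $a^2\le\Psi(h)$, the new pieces of step $j$ have total measure $O(\Phi_{j-1})=O(1)$. So the total measure of all pieces is always $O(J)$. On an inactive piece $\Psi(h)=O(R^{-1/4})$. Consequently
\[ \Phi_j\le(1-c_0)\Phi_{j-1}+O(JR^{-1/4}), \]
and $\Phi_S\le e^{-2J}$ if $C_1$ is large enough. The integral of $f$ never decreases, so it is at least $\int g=3/8$.

\subsection*{Conclusion of the proof}
Each step multiplies the number of pieces by at most $\exp(O(J^2))$. Hence there are at most $\exp(O(J^3))$ pieces, and each step adjoins banks of total size $O(J^3)$. It follows that
\[ N=O(MSJ^3)=O(J^6),\qquad q=\ell_1\cdots\ell_S=\exp(O(J^3)). \]

Put $L=R^{S+1}$ and restrict $x$ to the values $t/L$, $t\in\Z$. The restriction vanishes for $|t|>L$. It is admissible, because a positive definite function remains so on a subgroup. On each piece $f$ varies by $O(1/R)$ between consecutive points of this grid. So the normalized Riemann sums of $f$ and of $f(1-f)$ differ from the integrals by $O(J/R)$, and the normalized sum of the absolute differences is $O(J/R)$ as well. Therefore the restriction satisfies $\cD(f)\ll e^{-2J}\sum f$. It takes the value $1$ at some point with $t=0$.

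The product of six copies of this function, in separate variables, has the properties stated in Proposition \ref{model}. \qed

\section{Singular symmetric matrices}\label{secmatrix}

We now replace each of the $N$ coordinates $\Z_3$ by a group $\F_p^6$, in which the Fourier transform imitates $T$.

Let $p\equiv1\pmod3$ be a prime, and write $p=\varpi\bar\varpi$ with $\varpi\in\Z[\omega]$, $\varpi\equiv-1\pmod3$. Let $\chi$ be the cubic residue character modulo $\varpi$, regarded as a character of $\F_p^*$. Let $\eta$ be the quadratic character, and let $\gs(\cdot)$ denote Gauss sums. We use the classical formulas
\[ \gs(\chi)^3=p\varpi,\qquad\gs(\chi)\gs(\chi\eta)=\bar\chi(4)\gs(\chi^2)\gs(\eta), \]
see \cite[Chapter 9]{IR} and \cite{BEW}. They show that the number $z=\gs(\chi\eta)/\gs(\eta)$, which has modulus $1$, satisfies
\begin{equation}\label{angle}
z^3=\bar\varpi/\varpi.
\end{equation}

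Let $V\subset\F_p^6$ consist of the points
\[ y=\Bigl(r+\frac{u^2}w,\ rs+\frac{uv}w,\ rs^2+\frac{v^2}w,\ u,\ v,\ w\Bigr),\qquad r,w\in\F_p^*,\quad s,u,v\in\F_p. \]
These coordinates are the entries of a generic symmetric $3\times3$ matrix of rank $2$. The parameters are determined by $y$, so $|V|=p^3(p-1)^2$. Define the \emph{label} $\sigma(y)\in\Z_3$ by $\chi(r)=\omega^{\sigma(y)}$. The three labels are equally frequent, $V=-V$, and $\sigma(-y)=\sigma(y)$.

Let $A_3$ denote averaging over the third coordinate. The other five coordinates of a point of $V$ determine the third. Hence $A_31_V\le1/p$. Both $1_V$ and $A_31_V$ vanish where the last coordinate is $0$.

\begin{Lemma}\label{matrix}
There are functions $\Theta$ and $\sigma^*$ on the dual of $\F_p^6$, with values in $\R$ and $\Z_3$ respectively, such that for each $a\in\Z_3$ the Fourier transform of $(1-A_3)(\omega^{a\sigma}1_V)$ equals
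\[ \Theta(\xi)\,z^{[a]}\,\omega^{a\sigma^*(\xi)}. \]
We have $\Theta(0)=0$ and $-p^2\le\Theta\le p^3$. The mean of $|\Theta|$ over the nonzero $\xi$ is at most $2p^2$.
\end{Lemma}

\begin{proof}
Write $\psi(x)=e(x/p)$ and $\gs=\gs(\eta)$. The operator $1-A_3$ deletes the frequencies $\xi=(\xi_1,\dots,\xi_6)$ with $\xi_3=0$, and there we put $\Theta=0$. Assume $\xi_3\ne0$ and put $\Delta=\xi_1-\xi_2^2/(4\xi_3)$. The transform is the product of the two sums
\begin{align*}
\Sigma_1&=\sum_{r\ne0}\sum_s\chi^a(r)\,\psi\bigl(r(\xi_1+\xi_2s+\xi_3s^2)\bigr),\\
\Sigma_2&=\sum_{w\ne0}\sum_{u,v}\psi\bigl((\xi_1u^2+\xi_2uv+\xi_3v^2)/w+\xi_4u+\xi_5v+\xi_6w\bigr).
\end{align*}
Summing over $s$ we find
\[ \Sigma_1=\gs\,\eta(\xi_3)\sum_{r\ne0}\chi^a\eta(r)\psi(r\Delta). \]
The character $\chi^a\eta$ is never principal. So $\Sigma_1=0$ if $\Delta=0$, and we put $\Theta=0$ there too. Otherwise
\[ \Sigma_1=\gs\,\gs(\chi^a\eta)\,\eta(\xi_3\Delta)\,\bar\chi^a(\Delta). \]
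In this case the quadratic form in $\Sigma_2$ is nondegenerate. Completing the squares, the sum over $u,v$ becomes $\gs^2\eta(\xi_3\Delta)\psi((\xi_6-\xi')w)$, where $\xi'$ depends only on $\xi_1,\dots,\xi_5$. Thus
\[ \Sigma_2=\gs^2\eta(\xi_3\Delta)\bigl(p1_{\xi_6=\xi'}-1\bigr). \]
Since $\gs^4=p^2$ and $\gs(\chi^a\eta)/\gs=z^{[a]}$, the formula holds with
\[ \Theta=p^2\bigl(p1_{\xi_6=\xi'}-1\bigr),\qquad\omega^{\sigma^*}=\bar\chi(\Delta). \]
The bounds follow, as $\sum|\Theta|\le p^5\cdot2p^2(p-1)$.
\end{proof}

We want $z$ to be close to $\zeta$. For this we quote Hecke's theorem on primes in sectors, with the classical error term (\cite{Hecke,Mitsui}; see also \cite[Chapter 5]{IK}).

\begin{Lemma}\label{hecke}
Uniformly for all arcs $I$ of the unit circle, the number of primes $\varpi\equiv-1\pmod3$ of $\Z[\omega]$ with $|\varpi|^2\le x$ and $\varpi/|\varpi|\in I$ is
\[ \frac{|I|}{2\pi}\operatorname{li}x+O\bigl(x\exp(-c\sqrt{\log x})\bigr), \]
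where $c>0$ is an absolute constant.
\end{Lemma}

From now on $f,B,N,q,L$ are those of Proposition \ref{model}. Choose $X=\exp(C_3J^6)$ so that $X\ge3^N$ and $X\ge(4L+1)^6q^6$, and put
\[ \kappa=X^{-20},\qquad p_0=\exp(C_4J^{12}), \]
where $C_4$ is a large constant. By \eqref{angle} and Lemma \ref{hecke} there are distinct primes $p_1,\dots,p_N\in[p_0,2p_0]$ whose numbers $z_j$ satisfy $|z_j^3-\zeta^3|\le\kappa X^{-2}$. Multiplying $z_j$ by a cube root of unity only adds a constant to $\sigma_j^*$. So we may assume that $|z_j-\zeta|\le\kappa X^{-2}$. Write
\[ Q=\prod_jp_j,\qquad G=\prod_j\F_{p_j}^6,\qquad G^*=\prod_j\bigl(\F_{p_j}^6\setminus\{0\}\bigr). \]
Then $|G|=Q^6$ and $\log Q=O(J^{18})$. We call a character of $G$ \emph{full} if it is nonprincipal on every factor.

For $b\in B$ define $v_b$ on $G$ by
\[ v_b(y)=f\bigl(b,\sigma_1(y_1),\dots,\sigma_N(y_N)\bigr)\prod_j1_{V_j}(y_j). \]
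Let $v_b^\circ$ be the result of applying $1-A_3$ to $v_b$ in each of the $N$ factors. Put $\rho=\prod_j|V_j|/|G^*|$, so that $1/(2Q)\le\rho\le1/Q$.

\begin{Prop}\label{realize}
(a) The functions $v_b$ and $v_b^\circ$ vanish outside $G^*$. Their means over $G^*$ are $\rho_b=\rho\,\E_sf(b,s)$ and $0$. The average of $v_b$ over any one factor of $G$ is everywhere at most $1/p_0$.

(b) We have $|v_b-v_b^\circ|\le2N/p_0$, and the mean of $|v_b-v_b^\circ|$ over $G^*$ is at most $2^N\rho$.

(c) There are functions $\Theta$ and $\sigma^*$ on $\hat G$, independent of $b$, such that
\[ \hat v_b^\circ(\xi)=\Theta(\xi)\Bigl(\bigl(Tf(b,\cdot)\bigr)(\sigma^*(\xi))+O(\kappa)\Bigr). \]
Here $-Q^3/p_0\le\Theta\le Q^3$. The function $\Theta$ vanishes except at full characters, and the mean of $|\Theta|$ over these is at most $2^NQ^2$.
\end{Prop}

\begin{proof}
Part (a) is clear from the properties of $V$ and from $\hat v_b^\circ(0)=0$. Part (b) follows from
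\[ |v_b-v_b^\circ|\le\prod_j(1_{V_j}+A_31_{V_j})-\prod_j1_{V_j}. \]
For (c), expand $f(b,\cdot)$ in the characters of $\Z_3^N$ and apply Lemma \ref{matrix} in each factor, with $\Theta=\prod\Theta_j$ and $\sigma^*=(\sigma_j^*)$. The absolute values of the coefficients add up to at most $3^{N/2}$. So replacing every $z_j$ by $\zeta$ causes an error of at most $3^{N/2}N\kappa X^{-2}\le\kappa$. A negative value of $\Theta$ must contain a factor $-p_j^2$, which gives the lower bound.
\end{proof}

\section{Random superposition}\label{secrandom}

The functions $v_b^\circ$ have the right Fourier transforms, but they take small negative values. In a sum of many random copies the differences $v_b-v_b^\circ$ average out to a constant. The copies will occasionally overlap, and we use one more prime $\ell$ to make the overlaps behave like random noise.

Let $\ell$ be a prime with $Q^{12}\le\ell\le\exp(J^{19})$, and let $k$ be an integer with $\kappa Q/100\le k\le\kappa Q$. Put $\Gamma=G\times\F_\ell^6$. For $b=(t,c)\in B$ define
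\[ \mu_b=k\rho_b+\kappa^2\prod_{j=1}^6\max\bigl(2-|t_j|/L,\,0\bigr). \]
This function of $b$ has a nonnegative Fourier transform, because $f$ is admissible and $T$ preserves means. At most $X$ values of $b$ have $\mu_b\ne0$. Since $\sum f\ge1$, we have
\begin{equation}\label{mass}
\sum_b\mu_b=(1+o(1))\,k\sum_b\rho_b\gg\kappa/X.
\end{equation}

\begin{Prop}\label{superpose}
There is an even function $F:B\times\Gamma\to[0,1]$, vanishing unless $\|t\|_\infty\le2L$, such that
\[ \sum F=\frac{|\Gamma|}{1+66\kappa^2}\sum_b\mu_b,\qquad\cD(F)\ll e^{-J}\sum F,\qquad\hat F\ge-X^4\kappa|\Gamma|^{1/2}. \]
\end{Prop}

Put $\cL=\log(X|\Gamma|)=O(J^{19})$. We use Freedman's inequality \cite{Freedman} in the following form. Suppose that martingale differences are bounded by $H$, and that their conditional variances add up to at most $W$. Then their sum is $O(\cL(\sqrt W+H))$ outside an event of probability $e^{-C\cL}$, where $C$ is any prescribed constant. In particular, a sum of independent variables with values in $[0,H]$ and total mean $m$ is $O(\cL(m+H))$ outside such an event. We apply these estimates $e^{O(\cL)}$ times, so with positive probability they all hold.

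\begin{proof}
Identify $\F_\ell^6$ with $\K^2$, where $\K=\F_{\ell^3}$. Choose distinct $c_1,\dots,c_k\in\K$, and consider the $\F_\ell$-subspaces
\[ H_{i,a}=\{(x,\,ax+c_ix^\ell):x\in\K\},\qquad1\le i\le k,\quad a\in\K. \]
For each $i$, every point with nonzero first coordinate lies in exactly one $H_{i,a}$. Any two subspaces with the same $i$ span $\K^2$. Two subspaces with different $i$ meet in at most a line, since a polynomial of degree $\ell$ has at most $\ell$ roots.

Attach to the subspaces independent, uniformly random automorphisms $\pi_{i,a}\in\prod_j\mathrm{GL}_6(\F_{p_j})$ of $G$. Such an automorphism takes a given point of $G^*$ to a uniform point of $G^*$, and a given full character to a uniform full character.

Call $(y,x)\in G\times\K^2$ \emph{regular} if $y\in G^*$ and the first coordinate of $x$ is nonzero. The proportion of irregular points is $O(N/p_0)$. Fix $b$. At a regular point put
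\[ u_i=v_b(\pi_{i,a}y),\qquad u_i^\circ=v_b^\circ(\pi_{i,a}y),\qquad\text{where }x\in H_{i,a}, \]
and
\[ U_b=1-\prod_{i=1}^k(1-u_i),\qquad\overline U_b=1-(1-\rho_b)^k. \]
At a given regular point the $u_i$ are independent with mean $\rho_b$, and $k\rho_b\le\kappa$. Telescoping gives
\begin{align}
U_b-\overline U_b&=\sum_i(1-\rho_b)^{k-i}(u_i-\rho_b)\prod_{i'<i}(1-u_{i'})\label{tele}\\
&=\theta_b\sum_i(u_i-\rho_b)+\cE_b,\notag
\end{align}
where $\theta_b=(1-\rho_b)^{k-1}=1+O(\kappa)$ and
\[ \cE_b=\sum_i(1-\rho_b)^{k-i}(u_i-\rho_b)D_i,\qquad D_i=\prod_{i'<i}(1-u_{i'})-(1-\rho_b)^{i-1}. \]
Note that $\E D_i=0$ and $\E D_i^2\le\kappa$. At irregular points we set $U_b=\overline U_b$, and we let $u_i-\rho_b$, $u_i^\circ$ and $\cE_b$ be $0$.

Let $E_j$ denote averaging over the $j$-th factor of $G$, let $E_0$ denote averaging over $\K^2$, and put $\Pi=\prod_{j=0}^N(1-E_j)$. This projection retains exactly the characters $(\xi,\gamma)$ with $\xi$ full and $\gamma$ nonprincipal. Define
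\[ Y_b=\Pi\Bigl(\theta_b\sum_iu_i^\circ+\cE_b\Bigr). \]

\medskip\noindent\emph{Step 1. We have $|U_b-\overline U_b-Y_b|\le\kappa^2$ everywhere.}
The difference in question is
\begin{equation}\label{diff}
(1-\Pi)(U_b-\overline U_b)+\theta_b\,\Pi\sum_i(u_i-\rho_b-u_i^\circ).
\end{equation}
At each point the last sum has independent terms of mean $0$. By Proposition \ref{realize}(b) they are $O(N/p_0)$, and their total variance is $O(X/p_0)$. So this sum is $O(\cL\sqrt{X/p_0})$.

Next apply $E_j$, with $j\ge1$, to \eqref{tele}. The terms become martingale differences in $i$. The $i$-th is bounded by $E_ju_i+\rho_b$, which is at most $2/p_0$ and has expectation at most $2\rho$. So the conditional variances add up to $O(1/p_0)$, and $E_j(U_b-\overline U_b)=O(\cL/\sqrt{p_0})$. If we apply $E_0$ instead, we get $k\ell^3$ martingale differences, one for each pair $(i,a)$ in order of increasing $i$. Each is bounded by $\ell^{-3}$, and the same estimate follows.

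Now $1-\Pi=\sum_j\prod_{j'<j}(1-E_{j'})E_j$, and each $1-E_j$ has norm at most $2$ on bounded functions. Hence \eqref{diff} is $O(2^N\cL\sqrt{X/p_0})$, which is less than $\kappa^2$.

\medskip\noindent\emph{Step 2. If $\xi$ is full and $\gamma$ is nonprincipal, then}
\begin{equation}\label{overlap}
|\hat\cE_b(\xi,\gamma)|\ll\cL^2\kappa|\Gamma|^{1/2}.
\end{equation}
The functions $D_i(y,x)$ depend on $x$ only through the line $\Lambda$ that it spans. Let $\gamma_\Lambda\in\{\ell-1,-1\}$ be the sum of $\gamma$ over the nonzero points of $\Lambda$. Then
\[ \hat\cE_b(\xi,\gamma)=\sum_{i,a}(1-\rho_b)^{k-i}Z_{i,a}(\pi_{i,a}), \]
where
\[ Z_{i,a}(\pi)=\sum_{\Lambda\subset H_{i,a}}\gamma_\Lambda W_{i,\Lambda}(\pi),\qquad W_{i,\Lambda}(\pi)=\sum_{y\in G^*}\bigl(v_b(\pi y)-\rho_b\bigr)D_i(y,\Lambda)\xi(y). \]
Put $n_{i,a}=\sum_{\Lambda\subset H_{i,a}}\gamma_\Lambda^2$. We have $n_{i,a}\le\ell^4$ always, and $n_{i,a}\le\ell^3$ unless $\gamma$ is principal on $H_{i,a}$. The exception occurs for at most one $a$ for each $i$. So $\sum_an_{i,a}\le2\ell^6$.

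Fix $i$, $a$ and an automorphism $\pi$. Different lines of $H_{i,a}$ lie in different subspaces $H_{i',a'}$ for every $i'<i$. Hence the variables $W_{i,\Lambda}(\pi)$, $\Lambda\subset H_{i,a}$, are independent. They have mean $0$, are bounded by $|G|$, and have a common variance $s_i(\pi)^2$. Thus we may assume that
\begin{equation}\label{good}
|Z_{i,a}(\pi)|\ll\cL\bigl(s_i(\pi)\sqrt{n_{i,a}}+\ell|G|\bigr)\qquad\text{for all }\pi.
\end{equation}
This event depends only on the automorphisms with first index less than $i$.

The average of $s_i(\pi)^2$ over $\pi$ is the same for all full $\xi$. Indeed, composing all the automorphisms with a fixed one does not change their joint distribution. There are $|G^*|$ full characters, so Parseval's identity gives
\[ \E_\pi s_i(\pi)^2\le\frac{|G|}{|G^*|}\sum_{y\in G^*}\E\bigl(v_b(\pi y)-\rho_b\bigr)^2\,\E D_i(y,\Lambda)^2\le|G|\rho\kappa. \]

The variables $Z_{i,a}(\pi_{i,a})$, taken in order of increasing $i$, are martingale differences. They remain so if we replace them by $0$ whenever \eqref{good} fails. They are then $O(\cL\ell^2|G|)$, and their conditional variances add up to
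\[ O\bigl(\cL^2(k|G|\rho\kappa\ell^6+k\ell^5|G|^2)\bigr)=O(\cL^2\kappa^2|\Gamma|). \]
Here we used $k\rho\le\kappa$, $\ell\ge|G|^2$ and $1/\kappa\le Q$. Since also $\ell^2|G|\le\kappa|\Gamma|^{1/2}$, Freedman's inequality gives \eqref{overlap}.

\medskip\noindent\emph{Step 3. For every character $\vartheta$ of $B$ and every character $(\xi,\gamma)$ of $\Gamma$,}
\begin{equation}\label{positive}
\operatorname{Re}\sum_b\vartheta(b)\hat Y_b(\xi,\gamma)\ge-X^4\kappa|\Gamma|^{1/2}.
\end{equation}
We may assume that $\xi$ is full and $\gamma$ is nonprincipal. By Step 2 the functions $\cE_b$ contribute $O(X\cL^2\kappa|\Gamma|^{1/2})$. Write $\xi_{i,a}=\xi\circ\pi_{i,a}^{-1}$. These are independent uniform full characters. The remaining contribution is
\[ \sum_{i,a}\bigl(\ell^3\,1_{\gamma|H_{i,a}\equiv1}-1\bigr)\,\Sigma(\xi_{i,a}),\qquad\Sigma(\xi')=\sum_b\vartheta(b)\theta_b\hat v_b^\circ(\xi'). \]
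We have $|Tf|\le3^{N/2}\le X$, so Proposition \ref{realize}(c) gives
\[ \Sigma(\xi')=\Theta(\xi')\bigl(\tilde f(\vartheta,\sigma^*(\xi'))+O(\kappa X^2)\bigr),\qquad0\le\tilde f\le X^2. \]
Hence, whatever $\vartheta$ is, $|\Sigma|\ll X^2|\Theta|$ and $-\operatorname{Re}\Sigma\le O(X^2\Theta')$, where
\[ \Theta'=\max(-\Theta,0)+\kappa|\Theta|\le2\kappa Q^3. \]
Both $|\Theta|$ and $\Theta'$ have mean at most $XQ^2$ over the full characters. The character $\gamma$ is principal on at most $k$ of the subspaces, and the sum of $\Theta'(\xi_{i,a})$ over these is
\[ O\bigl(\cL(kXQ^2+\kappa Q^3)\bigr)=O(\cL X\kappa Q^3). \]
The sum of $|\Theta(\xi_{i,a})|$ over all $k\ell^3$ subspaces is $O(\cL X\kappa Q^3\ell^3)$. As $Q^3\ell^3=|\Gamma|^{1/2}$, this proves \eqref{positive}.

\medskip\noindent\emph{Step 4. The function $F$.}
Fix automorphisms for which all these estimates hold, and put
\[ F(b,\cdot)=\frac{Y_b+\mu_b}{1+66\kappa^2}. \]
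This function is even, as all its ingredients are invariant under negation of all the variables. If $\|t\|_\infty>L$, then $U_b=Y_b=0$. Otherwise $\mu_b-k\rho_b\in[\kappa^2,64\kappa^2]$ and $k\rho_b-\overline U_b\in[0,\kappa^2]$. By Step 1, in both cases
\[ 0\le Y_b+\mu_b-U_b\le66\kappa^2. \]
So $0\le F\le1$ and $F=U+O(\kappa^2)$. The formula for $\sum F$ holds because $Y_b$ has mean $0$. The bound for $\hat F$ follows from Step 3 and the positivity of the transform of $\mu$.

At regular points $U_b(1-U_b)\le\sum_iu_i(1-u_i)$, and $|U_b-U_{b'}|$ is at most the sum of the corresponding differences of the $u_i$. Summing over all points we obtain
\[ \cD(F)\le|\Gamma|\,k\rho\,3^{-N}\cD(f)+O\bigl(X|\Gamma|(\kappa^2+N/p_0)\bigr). \]
The first term is at most $e^{-J}|\Gamma|k\sum_b\rho_b$, and the second is negligible by \eqref{mass}.
\end{proof}

\section{Passage to the integers}\label{secint}

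A function that varies slowly in $t$ can be moved to a torsion-free group without loss of positivity.

\begin{Lemma}\label{unfold}
Let $F:\Z^6\times\Z_m^6\to[0,1]$ be even, vanish unless $\|t\|_\infty\le2L$, and satisfy $\hat F\ge-K$. Then there is an even function $\phi:\Z\to[0,1]$, supported in $[-(6Lm)^6,(6Lm)^6]$, such that
\[ \sum\phi=\sum F,\qquad\sum\phi(1-\phi)\ll\cD(F),\qquad\hat\phi\ge-K. \]
\end{Lemma}

\begin{proof}
Put $h(x)=\prod_{j=1}^6\max(1-|x_j|/m,0)$, and define on $\Z^6$
\[ \phi_0(x)=\sum_th(x-mt)\,F(t,x\bmod m). \]
The weights $h(x-mt)$ add up to $1$ if we sum over $t$ with $x$ fixed. They also add up to $1$ if we sum over $x$ in a residue class with $t$ fixed. Hence $0\le\phi_0\le1$ and $\sum\phi_0=\sum F$.

The value $\phi_0(x)$ is an average of the values of $F$ at the corners of a unit cube. So $\phi_0(1-\phi_0)$ is the average of $F(1-F)$ plus the variance of these values. The variance is at most the sum of the absolute differences along the edges of the cube. Summing over $x$ gives $\sum\phi_0(1-\phi_0)\ll\cD(F)$.

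Fourier inversion on $\Z_m^6$ yields, for $\theta\in(\R/\Z)^6$,
\[ \hat\phi_0(\theta)=m^{-6}\sum_{\xi\in\Z_m^6}\hat h(\theta-\xi/m)\,\hat F(m\theta,\xi). \]
The Fej\'er weights $m^{-6}\hat h(\theta-\xi/m)$ are nonnegative and add up to $1$. Therefore $\hat\phi_0\ge-K$.

The homomorphism $x\mapsto\sum_jx_j(6Lm)^{j-1}$ is injective on the support of $\phi_0$. We use it to transfer $\phi_0$ to $\Z$. The transform of the resulting function $\phi$ is a restriction of $\hat\phi_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $J=c_1(\log n)^{1/18}$, with $c_1$ so small that $Q\le n^{1/100}$.

We first choose $\ell$ and $k$. For $k=\lfloor\kappa Q\rfloor$, the sum $\sum F$ in Proposition \ref{superpose} is $\ell^6$ times a number between $1$ and $Q^7$ that does not depend on $\ell$. By Bertrand's postulate there is a prime $\ell$ for which this sum lies between $2n+1$ and $64(2n+1)$. This prime satisfies $Q^{12}\le\ell\le n\le\exp(J^{19})$. Now decrease $k$ to the least value for which the sum is still at least $2n+1$. By \eqref{mass} we have $k\ge\kappa Q/100$, and
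\[ 2n+1\le\sum F\le(2n+1)(1+2/k),\qquad|\Gamma|\ll Xn/\kappa. \]
Since $\kappa=X^{-20}$, it follows that $\hat F\ge-\sqrt n/X$.

The numbers $q,Q,\ell$ are pairwise coprime. So $B\times\Gamma\cong\Z^6\times\Z_m^6$ with $m=qQ\ell$, and Lemma \ref{unfold} applies. Multiply the resulting function by a constant $1-O(1/k)$, not exceeding $1$, so that its sum over the positive integers becomes exactly $n$. We obtain numbers $\phi(a)\in[0,1]$, $1\le a\le n_1$, where
\[ n_1=(6Lm)^6\ll X^{22}n, \]
such that
\[ \sum_a\phi(a)=n,\qquad\sum_a\phi(a)(1-\phi(a))\ll e^{-J}n,\qquad\sum_a\phi(a)\cos ax\ge-\frac{\sqrt n}X-1. \]

Let $A$ contain each $a$ independently with probability $\phi(a)$. Apply Bernstein's inequality at $n_1^3$ equally spaced points, and use the trivial bound for the derivative between them. With positive probability,
\[ \Bigl|\sum_{a\in A}\cos ax-\sum_a\phi(a)\cos ax\Bigr|\ll e^{-J/2}\sqrt n\log n\qquad\text{for all }x. \]
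The case $x=0$ shows that we can make $|A|=n$ by adding or deleting $O(e^{-J/2}\sqrt n\log n)$ elements of $[1,n_1]$. Then
\[ K(A)\ll e^{-J/2}\sqrt n\log n,\qquad\max A\le n\exp(O(J^6)), \]
which proves the theorem.
\end{proof}

\begin{Rem}
To reach the defect $e^{-J}$, the rounding in Section \ref{secround} takes at least a constant times $J$ steps. Every step uses new primes, and each of these must exceed $e^J$ to make the negative values of $\Theta$ harmless. So even an economical version of this construction would need $\log n\gg J^2$, and a power saving seems to require a further idea.
\end{Rem}

\end{document}
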